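\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}

\newcommand{\Af}{\mathbb A}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}

\begin{document}

\title[Rational points on K3 surfaces of degree two]
{Rational points on K3 surfaces of degree two\\ in characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{14J28, 14G05, 14G17}

\begin{abstract}
We prove that rational points are potentially dense on the general K3
double plane in characteristic $2$ with reducible branch cubic. These
surfaces have $17$ moduli, and the generic one has Picard number~$1$.
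\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

It is conjectured that the rational points of a K3 surface over a global
field are potentially dense, that is, Zariski dense after a finite
extension of the field. Over number fields Bogomolov and Tschinkel
\cite{BT} proved this for surfaces with an elliptic fibration or with
infinitely many automorphisms, following work of Harris and Tschinkel
\cite{HaT} on quartics containing a line. In characteristic $2$ it holds
for supersingular K3 surfaces, which are unirational \cite{RS}. All these
results use divisor classes that are independent of the polarization.

Much less is known when the geometric Picard number is $1$. Van Luijk
\cite{vL} constructed such quartics over $\QQ$ with infinitely many
rational points, and Mart\'{\i}nez-Mar\'{\i}n \cite{Ma} did the same in
degree $2$, but the points they find lie on a curve. Hassett and
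Tschinkel \cite{HT} obtained density for very general pencils of low
degree over $\mathbb{C}$; their argument needs an uncountable field of
constants. A construction in degree $22$ in characteristic $0$ is
proposed in \cite{Kar}. Picard number $1$ is regarded as the principal
open case of the conjecture, see \cite{Go}.

In this paper we prove the conjecture for the general member of a family
in characteristic $2$ that has codimension $2$ in the moduli space and
carries no extra divisor class. In characteristic $2$ a K3 double plane
is branched along a cubic curve. We consider those for which this cubic
contains a line. If we put the line at infinity, the surface has an
affine equation
$$
z^2+a(x,y)\,z=f(x,y), \qquad \deg a\leq 2,\quad \deg f\leq 6 . \eqno(1)
$$
Let $\cU\subset \Af^{34}_{\FF_2}$ be the open set of pairs $(a,f)$ for
which the projective surface defined by (1) is smooth. Reducible cubics
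have codimension $2$ among all cubics, so $\cU$ accounts for $17$ of the
$19$ moduli. We prove two theorems.

\begin{theorem}\label{main}
There exist a dense open subscheme $\cU^0$ of $\cU$ and an integer $d$
with the following property. Let $K$ be a field of characteristic $2$ that
is not algebraic over $\FF_2$, and let $X$ be the K3 surface given by a
point of $\cU^0(K)$. Then $X(L)$ is Zariski dense in $X$ for some
extension $L/K$ of degree at most $d$.
\end{theorem}

\begin{theorem}\label{global}
Let $K$ be a global field of characteristic $2$. The points of $\cU(K)$
for which $X$ has geometric Picard number $1$ and $X(K)$ is Zariski dense
in $X$ form a Zariski dense subset of $\cU_K$.
\end{theorem}

Our argument does not apply to surfaces with an irreducible branch cubic,
and it gives nothing in characteristic $0$.

A K3 surface is swept out by singular curves of genus $1$, an observation
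of Bogomolov and Mumford, see \cite{MM}. For a double plane in
characteristic $0$ one takes the inverse images of the tangents to the
branch sextic, and these are parametrized by a curve of genus $10$. For
the surfaces (1) we find such a family parametrized by $\PP^1$. The main
point is that this family has a bisection of genus at most $1$
(Proposition~\ref{genus}). We then spread out its rational points by the
group law in the fibres, as is done in \cite{BT,HaT}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Double planes in characteristic $2$}

All fields have characteristic $2$, except for the coefficient fields of
sheaves and characters. The homogeneous part of degree $i$ of a polynomial
$g$ in $x,y$ is denoted by $g_i$. To a pair $(a,f)$ as in (1) we attach
the surface
$$
X:\quad z^2+w^3a(x/w,y/w)\,z=w^6f(x/w,y/w)
$$
in $\PP(1,1,1,3)$, where $z$ has weight $3$. It is a double cover of
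$\PP^2$, and if it is smooth it is a K3 surface. We write $\rho(X)$ for
its geometric Picard number.

The group $G$ of coordinate changes
$$
(x,y,z)\mapsto (g(x,y),\, z+h(x,y)),
$$
with $g$ an invertible affine transformation and $\deg h\leq 3$, acts on
the space $\Af^{34}$ of pairs $(a,f)$ without changing the isomorphism
class of $X$. As a variety $G$ is an open subset of $\Af^{16}$.

We shall work with equations of the special shape
$$
z^2+az=xy\,q^2+b, \qquad b=x\,e+a(0,y)^2(\alpha y+\beta). \eqno(2)
$$
Here $q$ is a quadratic form in $x,y$, the polynomial $e(x,y)$ has degree
$\leq 4$, and $\alpha,\beta$ are scalars. Thus $\deg b\leq 5$. The tuples
$(a,q,e,\alpha,\beta)$ form an affine space $\cN$ over $\FF_2$ of
dimension $6+3+15+2=26$. If $a(0,y)\neq 0$, the substitution
$z=a(0,y)\eta$ shows that the inverse image in $X$ of the line $x=0$ is
birational to the curve
$$
\eta^2+\eta=\alpha y+\beta , \eqno(3)
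$$
whose geometric components are rational. We shall see in
Proposition~\ref{dominant} that the general equation (1) can be brought
into the form (2).

\begin{lemma}\label{smooth}
The surface given by {\rm (2)} is smooth along $w=0$ if and only if $q$
and $b_5$ have no common zero on $\PP^1$.
\end{lemma}
\begin{proof}
On $w=0$ we have $z^2=xyq^2$. The partial derivatives of the equation
with respect to $x,y,z,w$ are there equal to $yq^2$, $xq^2$, $0$ and
$a_2z+b_5$. The first two vanish exactly when $q=0$, and then $z=0$.
\end{proof}

In particular, the choice $a=1$, $q=y^2$, $e=x^4$, $\alpha=\tau$,
$\beta=0$ gives a family
$$
X_\tau:\quad z^2+z=xy^5+x^5+\tau y \eqno(4)
$$
that is smooth for all $\tau\in\Af^1$. So the open set
$\cN^{\rm sm}\subset\cN$ of smooth surfaces is not empty. It comes with a
morphism $\cN^{\rm sm}\to\cU$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Curves of genus $1$}

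Fix an equation (2) over a field $L$, with $q\neq 0$. For a variable $s$
we put
$$
A=a_2(1,s^2),\qquad B=b_5(1,s^2),\qquad Q=q(1,s^2),\qquad
v=\frac{B+sAQ}{Q^2}\, .
$$
We restrict the double cover to the lines $y=s^2x+v$. The function $v$ is
chosen so that the inverse image of this line is singular at infinity.

\begin{lemma}\label{quartic}
The substitution $y=s^2x+v$, $z=z_1+sQx^3$ transforms {\rm (2)} into an
equation
$$
E_s:\quad z_1^2+a_s(x)\,z_1=f_s(x) \eqno(5)
$$
over $L[s,Q^{-1}]$ with $\deg a_s\leq 2$ and $\deg f_s\leq 4$. Moreover,
$$
a_s(0)=a(0,v),\qquad f_s(0)=a(0,v)^2(\alpha v+\beta).
$$
\end{lemma}
\begin{proof}
We have $a_s(x)=a(x,s^2x+v)$, and $f_s$ is the restriction to the line of
$$
xyq^2+b+s^2Q^2x^6+sQx^3a .
$$
On the line $q^2$ equals $Q^2x^4$ plus terms of degree $\leq 2$ in $x$.
Hence $xyq^2$ equals $s^2Q^2x^6+vQ^2x^5$ plus terms of degree $\leq 4$.
So the terms with $x^6$ in $f_s$ cancel, and the coefficient of $x^5$ is
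$vQ^2+B+sAQ=0$. The last assertion follows by putting $x=0$.
\end{proof}

We view $E_s$ as a curve of degree $4$ in $\PP(1,1,2)$. Its arithmetic
genus is~$1$. Consider the \'etale double cover
$$
\Gamma:\quad \eta^2+\eta=\alpha\, v(s)+\beta
$$
of the open set $Q\neq 0$ of the $s$-line. By Lemma~\ref{quartic} the
pullback of the family (5) to $\Gamma$ has the two sections
$$
P=\big(0,\ a(0,v)\,\eta\big),\qquad P'=\big(0,\ a(0,v)(\eta+1)\big).
$$

In general the rational function $v$ has degree $10$. Nevertheless
$\Gamma$ has genus at most $1$. To see this, suppose that the $26$
coordinates of our point of $\cN$ are squares in $L$. Then
$\alpha=\tilde\alpha^2$, $B=\tilde B^2$ and $Q=\tilde Q^2$, with
$\tilde\alpha\in L$ and with $\tilde B,\tilde Q\in L[s]$ of degree at most
$5$ and $2$ respectively.

\begin{proposition}\label{genus}
Under this assumption $\Gamma$ is birational over $L$ to the curve
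$$
\Gamma_1:\quad \zeta^2+\tilde Q\,\zeta=M,\qquad
M=\tilde\alpha\tilde B+\alpha sA+\beta Q, \eqno(6)
$$
and $\deg M\leq 4$. Hence each geometric component of $\Gamma$ has genus
$\leq 1$.
\end{proposition}
\begin{proof}
We have $\alpha v=(\tilde\alpha\tilde B/Q)^2+\alpha sA/Q$. Therefore
$\eta_1=\eta+\tilde\alpha\tilde B/Q$ satisfies $\eta_1^2+\eta_1=M/Q$, and
$\zeta=\tilde Q\eta_1$ satisfies (6). Clearly $\deg M\leq 5$. Let $c$ be
the coefficient of $y^2$ in $a$. By (2) the coefficient of $y^5$ in $b$
is $\alpha c^2$, so the coefficient of $s^5$ in $\tilde B$ is
$\tilde\alpha c$. The coefficient of $s^5$ in $sA$ is $c$. Thus $s^5$
occurs in $M$ with coefficient $\alpha c+\alpha c=0$. It follows that (6)
defines a reduced curve of arithmetic genus $1$ in $\PP(1,1,2)$.
\end{proof}

We next give a condition which ensures that $P'-P$ has infinite order.
Let $\cN^0\subset\cN^{\rm sm}$ be the set of points for which there is an
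element $s_0$ in the algebraic closure of the residue field such that
\begin{enumerate}
\item[(i)] $Q(s_0)\neq 0$ and $E_{s_0}$ is smooth and ordinary;
\item[(ii)] $s_0$ is an isolated zero of the function $a(0,v(s))$.
\end{enumerate}

\begin{lemma}\label{open}
The set $\cN^0$ is open and dense in $\cN$.
\end{lemma}
\begin{proof}
Condition (i) defines an open subset of $\cN\times\Af^1$. In it we
consider the hypersurface $a(0,v)=0$. Condition (ii) singles out the open
part of this hypersurface that is quasi-finite over $\cN$. This part is
flat over $\cN$, since its equation is not a zero divisor on the fibres.
Hence its image in $\cN$ is open.

To see that the image is not empty, take
$$
a=x+y,\qquad q=x^2,\qquad e=x^3y+x^2+1,\qquad \alpha=\beta=0 .
$$
Then $A=0$, $B=s^2$, $Q=1$, and $a(0,v)=v=s^2$. For $s_0=0$ the curve
$E_{s_0}$ is $z_1^2+xz_1=x^3+x$, which is smooth and ordinary. Thus
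$\cN^0$ is the intersection of two non-empty open subsets of $\cN$.
\end{proof}

\begin{proposition}\label{dense}
Let $X$ be given by a point of $\cN^0(L)$. If $\Gamma(L)$ is infinite,
then $X(L)$ is Zariski dense in $X$.
\end{proposition}
\begin{proof}
Let $\Gamma'$ be a component of $\Gamma$ with infinitely many $L$-points.
It is smooth and geometrically irreducible, and it has a geometric point
$\gamma$ above $s_0$. Let $\cE$ be the pullback of the family (5) to the
open subset of $\Gamma'$ where the fibres are smooth. This subset contains
$\gamma$. We make $\cE$ into an elliptic curve over it by taking $P$ as
the origin.

By (ii) the sections $P$ and $P'$ are distinct and meet above $\gamma$. So
$P'$ is a non-zero point of the formal group of $\cE$ over the completed
local ring $\bar L[[s-s_0]]$. In this formal group $[n](T)$ is $T$ times a
unit for odd $n$. Since the characteristic is $2$ and $E_{s_0}$ is
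ordinary, $[2](T)$ is $T^2$ times a unit. Hence $P'$ has infinite order.

The sections $nP'$ thus give infinitely many curves on the geometrically
irreducible surface $\cE$, each of them birational over $L$ to $\Gamma'$.
Therefore $\cE(L)$ is Zariski dense in $\cE$. The substitution of
Lemma~\ref{quartic} defines a rational map from $\cE$ to $X$ over $L$. It
is dominant, because the images of the fibres in $\PP^2$ are lines of
varying slope $s^2$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Monodromy and the Picard number}

Let $\ell$ be an odd prime and let $\pi:\mathcal X\to\cU$ be the family of
surfaces (1). We denote by $\cF\subset R^2\pi_*\QQ_\ell(1)$ the orthogonal
complement of the class of the inverse image of a line. It is a self-dual
lisse sheaf of rank $21$, pure of weight $0$.

For a connected scheme $V$ with a morphism to $\cU$, the monodromy group
of $V$ is the image of the arithmetic fundamental group $\pi_1(V)$ acting
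on a stalk of $\cF$. We call it \emph{large} if no non-zero vector has a
finite orbit. This property passes to bigger groups and to subgroups of
finite index. Divisor classes have finite Galois orbits. So if a point
${\rm Spec}(K)\to\cU$ has large monodromy group, then the corresponding
surface has $\rho(X)=1$.

\begin{proposition}\label{pencil}
The monodromy group of the family {\rm (4)} over $\Af^1_{\FF_2}$ is large.
\end{proposition}
\begin{proof}
The vectors with finite orbit form an invariant subspace, on which the
group acts through a finite quotient. It therefore suffices to show that
the group is irreducible and infinite. We do this by two standard methods,
a second moment and a test of the integrality of traces, cf.\ \cite{Ka}.

Let $\FF$ be a field with $N=2^n$ elements and put
$\psi(x)=(-1)^{{\rm Tr}_{\FF/\FF_2}(x)}$. For $\tau\in\FF$ we set
$$
S(\tau)=\sum_{y\in\FF}T(y)\,\psi(\tau y),\qquad
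T(y)=\sum_{x\in\FF}\psi(x^5+xy^5).
$$
The surface $X_\tau$ has $N^2+S(\tau)$ points over $\FF$ with $w\neq 0$
and $N+1$ points with $w=0$. So the trace of Frobenius on $\cF_\tau$ is
$S(\tau)/N$.

Since $(x+h)^5+x^5=x^4h+xh^4+h^5$ and $\psi(xh^4)=\psi(x^4h^{16})$, we
find
$$
T(y)^2=N\sum_{h\in\FF,\ h^{16}=h}\psi(h^5+hy^5).
$$
We sum over $y$. The term $h=0$ contributes $N^2$, and by Weil's bound
each of the at most $15$ other terms contributes $O(N^{3/2})$. By
Parseval's identity $\sum_\tau S(\tau)^2=N\sum_yT(y)^2$, hence
$$
\sum_{\tau\in\FF}\big(S(\tau)/N\big)^2=N+O(N^{1/2}). \eqno(7)
$$
Let $W$ be the space of coinvariants of $\cF\otimes\cF$ under the
geometric fundamental group of $\Af^1$. By the trace formula and
\cite[3.3.1]{De} the left side of (7) equals
$N\,{\rm Tr}({\rm Frob}^n\,|\,W)+O(N^{1/2})$. Thus
${\rm Tr}({\rm Frob}^n\,|\,W)$ tends to $1$. The eigenvalues of Frobenius
on $W$ have absolute value $1$, so $\dim W=1$. On $\Af^1$ the sheaf $\cF$
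is self-dual and geometrically semisimple \cite[3.4.1]{De}. It follows
that it is geometrically irreducible.

Now suppose that the monodromy group is finite. Then the traces
$S(\tau)/N$ are algebraic integers. Take $N=2^{10}$, so that
$x\mapsto x^5$ permutes $\FF$. For a non-trivial character $\chi$ of
$\FF^*$, extended by $\chi(0)=0$, let $g(\chi)=\sum_x\chi(x)\psi(x)$ be
the Gauss sum. If $\theta$ is a non-trivial character, then so are
$\theta^5$ and $\theta^{25}$. Summing successively over $\tau$, $y$ and
$x$ we get
$$
\begin{aligned}
\sum_\tau\theta^{25}(\tau)S(\tau)
&=g(\theta^{25})\sum_{x,y}\theta^{-5}(y^5)\,\psi(xy^5)\,\psi(x^5)\\
&=g(\theta^{25})\,g(\theta^{-5})\sum_x\theta(x^5)\psi(x^5)
=g(\theta^{25})\,g(\theta^{-5})\,g(\theta).
\end{aligned} \eqno(8)
$$
Let $\omega$ be the Teichm\"uller character, with values in
$\overline{\QQ}_2$. By Stickelberger's theorem \cite[Ch.~1, \S 2]{La}, for
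$0<m<N-1$ the $2$-adic valuation of $g(\omega^{-m})$ is the sum of the
binary digits of $m$. We choose $\theta=\omega^{-41}$. Modulo $1023$ we
have $25\cdot 41\equiv 2$ and $-5\cdot 41\equiv 818$. As
$$
818=2^9+2^8+2^5+2^4+2,\qquad 41=2^5+2^3+1,
$$
the right side of (8) has valuation $1+5+3=9$. But the left side is
divisible by $2^{10}$, a contradiction.
\end{proof}

\begin{corollary}\label{generic}
Let $F$ be a finitely generated extension of the function field of $\cN$.
Then ${\rm Spec}(F)\to\cU$ has large monodromy group. In particular, the
generic surface {\rm (2)} has $\rho=1$.
\end{corollary}
\begin{proof}
The monodromy group of $\cN^{\rm sm}$ contains that of the family (4), so
it is large. Since $\cN^{\rm sm}$ is normal, its generic point has the same
monodromy group. Passing to $F$ replaces this group by a subgroup of
finite index.
\end{proof}

We use this to show that (2) is a normal form for the general surface (1).

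\begin{proposition}\label{dominant}
The morphism $G\times\cN\to\Af^{34}$ given by the action of $G$ is
dominant.
\end{proposition}
\begin{proof}
Let $X$ be the surface at a geometric generic point of $\cN$, and let
$Z\subset G$ be the constructible set of coordinate changes $(g,h)$ that
transform its equation into another equation of the form (2). The conic
$a=0$ is irreducible, so $a$ does not vanish on a line. Hence the
transformed equation determines the parameters $(a',q',e',\alpha',\beta')$
in (2), and $Z$ has the same dimension as the fibre of our morphism over
the equation of $X$. Since $\dim (G\times\cN)=42$, it suffices to prove
that $\dim Z\leq 8$.

For $(g,h)\in Z$ consider the line in the plane of $X$ that becomes the
line $x=0$. By (3) its inverse image in $X$ contains a rational curve. The
lines obtained in this way form a constructible set. If this set contained
a curve, then $X$ would be dominated by a smooth projective birationally
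ruled surface $Y$. The group $H^2(Y,\QQ_\ell(1))$ is spanned by divisor
classes and maps onto $H^2(X,\QQ_\ell(1))$ by pushforward, so we would
have $\rho(X)=22$, cf.\ \cite{Sh}. This contradicts
Corollary~\ref{generic}. So there are only finitely many such lines, and
$g$ varies in a set of dimension at most $4$.

Now fix $g$, and with it the transformed polynomial $a'$. Let $k$ be the
difference of two polynomials $h$ with $(g,h)\in Z$. Then $k^2+a'k$ is the
difference of two right hand sides as in (2). In degree $6$ this says that
$k_3^2$ is $xy$ times a square, so $k_3=0$. Putting $x=0$ we see that for
$u=k(0,y)/a'(0,y)$ the function $u^2+u$ is a polynomial in $y$ of degree
$\leq 1$. Hence $u$ is constant. Thus $k$ lies in the span of $a'(0,y)$,
$x$, $x^2$ and $xy$, and we obtain $\dim Z\leq 4+4$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Rational points}

We need the following well-known fact.

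\begin{lemma}\label{nontorsion}
An elliptic curve over a field $L$ that is not algebraic over $\FF_2$ has
a point of infinite order over an extension of $L$ of degree $\leq 2$.
\end{lemma}
\begin{proof}
Choose $t\in L$ transcendental over $\FF_2$, an absolute value on $\bar L$
with $|t|<1$, and a Weierstrass equation over $L$ with integral
coefficients. In the formal group write $[2](T)=cT^r+\cdots$ with
$c\neq 0$; here $r\geq 2$. If $0<|T|<|c|$, then $0<|[2](T)|<|T|$, and
$|[n](T)|=|T|$ for odd $n$. So a point with such a parameter $T$ has
infinite order. This applies to a point with abscissa $t^{-m}$ for $m$
large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{open} and Proposition~\ref{dominant} the morphism
$G\times\cN^0\to\cU$ is dominant. We spread out a closed point of its
generic fibre. This gives a dense open set $\cU^0\subset\cU$ and a
subscheme of $G\times\cN^0$ that is finite and flat over $\cU^0$, say of
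degree $d_0\geq 1$.

Let $X$ be given by a point of $\cU^0(K)$. After an extension of degree
$\leq d_0$ it is given by a point of $\cN^0$. After an extension of degree
$\leq 2^{26}$ the coordinates of this point are squares. The field is
infinite, so after an extension of degree $\leq 2$ the smooth curve
$\Gamma$ has a rational point. The component of $\Gamma$ through this
point is geometrically irreducible, and by Proposition~\ref{genus} it is
birational to a component of $\Gamma_1$. If $\Gamma_1$ is smooth, it is an
elliptic curve, and by Lemma~\ref{nontorsion} it has infinitely many
points after one more extension of degree $\leq 2$.

If $\Gamma_1$ is not smooth, then over $\bar K$ it has a singular point.
This point lies above a zero of the binary quadratic form that belongs to
$\tilde Q$, so it is rational after an extension of degree $\leq 4$. We
move it to $s=\zeta=0$. Then $s$ divides $\tilde Q$ and $s^2$ divides $M$,
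and $\zeta/s$ satisfies the equation of a conic. Our component of $\Gamma$
is birational to a component of this conic and has a smooth rational
point. Hence it is a rational curve and has infinitely many points.

In both cases $\Gamma(L)$ is infinite for an extension $L/K$ of degree at
most $d=2^{29}d_0$, and Proposition~\ref{dense} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{global}]
We first parametrize surfaces (2) together with two points of $\Gamma_1$.
As variables we take the square roots of the $26$ coordinates of $\cN$,
and we require $\tilde\alpha\neq 0$. Write
$$
\tilde Q=Q_0+Q_1s+Q_2s^2,\qquad M=M_0+M_1s+\cdots+M_4s^4 .
$$
The coefficients of $1,s,\ldots,s^4$ in $\tilde B$ are the square roots of
the five coefficients of $e_4$. By (6) we may replace these five variables
by $M_0,\ldots,M_4$. We then substitute
$$
M_0=\zeta_0^2+Q_0\zeta_0,\qquad M_4=\zeta_\infty^2+Q_2\zeta_\infty
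$$
with new variables $\zeta_0,\zeta_\infty$. In this way we obtain an open
set $V\subset\Af^{26}$ and a dominant morphism $V\to\cN$, such that over
$V$ the projective curve $\Gamma_1$ has sections $p_0$ and $p_\infty$ above
$s=0$ and $s=\infty$. We shrink $V$ so that it maps to $\cN^0$ and
$\Gamma_1$ is smooth over it.

The triple $(\Gamma_1,p_0,p_\infty)$ is given by the independent variables
$Q_0,Q_1,Q_2$, $M_1,M_2,M_3$, $\zeta_0,\zeta_\infty$. Every curve of genus
$1$ with two distinct points over an algebraically closed field arises for
suitable values of these, since it has a map of degree $2$ to $\PP^1$
sending the two points to $0$ and $\infty$. Hence the $j$-invariant of
$\Gamma_1$ is not constant on $V$, and $p_\infty-p_0$ has infinite order
at the generic point of $V$.

By a theorem of Levin \cite{Le}, see also \cite{Po}, there is an integer
$m\geq 1$, depending only on $K$, that kills the torsion of $E(K)$ for all
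elliptic curves $E/K$ with non-constant $j$-invariant. We remove from
$V_K$ the locus where $j$ lies in the finite constant field of $K$, and
the locus where $m(p_\infty-p_0)=0$. These are proper closed subsets. Let
$V'$ be what remains. For each point of $V'(K)$ the set $\Gamma_1(K)$ is
infinite. So $X(K)$ is Zariski dense by Propositions~\ref{genus}
and~\ref{dense}.

To control the Picard number we use the specialization argument of Serre
\cite[\S 10.6]{Se} and Terasoma \cite{Te}. The monodromy group $H$ of $V'$
is large by Corollary~\ref{generic}. It is a compact $\ell$-adic Lie
group, so its Frattini subgroup $\Phi$ is open. The field $K$ is Hilbertian
\cite[Ch.~13]{FJ} and $V'$ is open in an affine space. Hence the points of
$V'(K)$ whose monodromy group maps onto the finite group $H/\Phi$ form a
Zariski dense set $\Sigma$. The monodromy group of such a point is all of
$H$, and therefore $\rho(X)=1$.

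The two properties that we proved for the points of $\Sigma$ are preserved
by $G(K)$. The set $G(K)\times\Sigma$ is Zariski dense in $G_K\times V'$,
and by Proposition~\ref{dominant} its image is Zariski dense in $\cU_K$.
\end{proof}

\begin{remark}
The action of Frobenius on $H^2(X,\mathcal O_X)$ is given by the
coefficient of $xyzw$ in the equation of $X$, which is the coefficient of
$xy$ in $a$. So the general surface in Theorems~\ref{main}
and~\ref{global} is ordinary. If $\rho(X)=1$, the curves $E_s$ do not come
from a fibration of $X$; the elliptic surface $\cE$ only dominates $X$.
\end{remark}

\begin{remark}
The hypothesis on $K$ in Theorem~\ref{main} cannot be dropped, as the case
of a finite field shows. We do not know whether one can take
$\cU^0=\cU$. For a special surface (1) our proof provides neither the
normal form (2) nor the infinite order of $P'-P$.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
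\end{document}
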